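\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\fbox{\textbf{Step #1}}\quad}

\begin{document}

\title[Log-supercritical Schr\"odinger equations]{Scattering for log energy-supercritical Schr\"odinger equations without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for $i\partial_t u+\triangle u=|u|^{\frac4{n-2}}u\,g(|u|)$, $n\in\{3,4,5\}$, with arbitrary data in $\dot H^1\cap\dot H^k$, where $k>1$ (and $k\le2$ if $n=5$). No symmetry is assumed. The result covers $g(s)=\log^\gamma\log(10+s^2)$ for every $\gamma>0$, and $g(s)=\log^\gamma(2+s^2)$ for $\gamma$ below a positive constant depending only on $n$. It was previously known for radial data and small powers of $\log\log$. The proof is an $\epsilon$-regularity argument on nested time intervals, driven by the interaction Morawetz inequality. For $g=1$ it gives a spacetime bound for nonradial energy-critical solutions that is exponential in a power of the energy.
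\end{abstract}

\maketitle

\section{Introduction}

Let $n\in\{3,4,5\}$. This paper concerns the defocusing equation
\begin{equation}\label{NLS}
i\partial_t u+\triangle u=|u|^{\frac4{n-2}}u\,g(|u|),\qquad u(0)=u_0\in\tilde H^k:=\dot H^1(\R^n)\cap\dot H^k(\R^n).
\end{equation}
We assume that $g\ge0$ is nondecreasing, that $z\mapsto g(|z|)$ is smooth on $\mathbb C$, and that for some $\gamma\geq 0$
\begin{equation}\label{Hyp}
s^j|g^{(j)}(s)|\le C_g\log^\gamma(2+s),\qquad s\ge0,\quad 0\le j\le3 .
\end{equation}
The energy is
\[
E(u):=\int_{\R^n}\Big(\frac12|\nabla u|^2+\int_0^{|u|}s^{\frac{n+2}{n-2}}g(s)\,ds\Big)dx .
\]

For $g=1$ the equation is energy-critical, and its local theory is due to Cazenave and Weissler \cite{CW}. Large radial solutions were treated by Bourgain \cite{B}, Grillakis \cite{G} and Tao \cite{Trad}. Tao's spacetime bound is exponential in a power of the energy. The symmetry assumption was removed by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} for $n=3$, by Ryckman and Visan \cite{RV} for $n=4$, and by Visan \cite{V} for $n\ge5$. These proofs use induction on energy and lead to bounds of tower type (see \cite[Section 8]{RV}). A proof by compactness for $n=3$ is in \cite{KV}. For some supercritical powers, on the other hand, smooth solutions blow up: see \cite{MRRS} for $n=5$ and \cite{BCGS} for $n\in\{3,4,5\}$.

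When $g$ is unbounded, \eqref{NLS} is barely supercritical. Wave equations of this kind were studied by Tao \cite{Twave}; see also \cite{CH}. The closest earlier results are those of Roy \cite{R1,R2}. In \cite{R2} scattering is proved for \emph{radial} data and $g(s)=\log^\gamma\log(10+s^2)$, where $\gamma<\frac1{2744},\frac1{1600},\frac1{3380}$ for $n=3,4,5$ respectively, $k>1$, and $k<\frac43$ if $n=5$. We remove the symmetry assumption and the restriction on $\gamma$, and we also reach powers of a single logarithm.

We begin with the local theory. Throughout,
\[
q:=\tfrac4{n-2},\qquad p:=q+1,\qquad 2^*:=\tfrac{2n}{n-2},\qquad I_3=I_4:=(1,\infty),\quad I_5:=(1,2].
\]
Thus $L^{2p}_{t,x}$ is the usual scattering norm. With $D:=|\nabla|$, set
\[
X_k(J,u):=\sum_{j\in\{1,k\}}\big(\|D^ju\|_{L^\infty_tL^2_x(J)}+\|D^ju\|_{L^2_tL^{2^*}_x(J)}\big).
\]

\begin{prop}\label{Local}
Let $k\in I_n$ and $\|u_0\|_{\tilde H^k}\le M$. There is $T=T(M)>0$ such that \eqref{NLS} has a unique solution $u\in C([-T,T],\tilde H^k)$ with $X_k([-T,T],u)<\infty$. Its energy is conserved.
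\end{prop}

The proof is routine and is recalled in the appendix. Our main result is the following.

\begin{thm}\label{Main}
Let $n\in\{3,4,5\}$. There is $\gamma_n^*>0$, depending only on $n$, with the following property. Let $g$ be as above with $\gamma<\gamma_n^*$ in \eqref{Hyp}, let $k\in I_n$, and let $u_0\in\tilde H^k$. Then the solution of \eqref{NLS} is global,
\[
\|u\|_{L^{2p}_{t,x}(\R)}+X_k(\R,u)\le C(n,k,g,\|u_0\|_{\tilde H^k}),
\]
and there are $u_\pm\in\tilde H^k$ with $\|u(t)-e^{it\triangle}u_\pm\|_{\tilde H^k}\to0$ as $t\to\pm\infty$.
\end{thm}

Every power of $\log\log(10+s^2)$ satisfies \eqref{Hyp} with an arbitrarily small positive exponent. Hence:

\begin{cor}
The conclusions of Theorem \ref{Main} hold for $g(s)=\log^\gamma\log(10+s^2)$ with any $\gamma>0$, and for $g(s)=\log^\gamma(2+s^2)$ with $0<\gamma<\gamma_n^*$.
\end{cor}

The proof does not rely on the global theory of the critical equation. It recovers that theory, and extends the exponential bound of \cite{Trad} to nonradial data.

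\begin{thm}\label{Crit}
Let $n\in\{3,4,5\}$, $g=1$ and $u_0\in\dot H^1$. Then the solution is global and
$\|u\|_{L^{2p}_{t,x}(\R)}\le\exp\big((2+E(u_0))^{C}\big)$ with $C=C(n)$.
\end{thm}

\begin{rem}
The constant $\gamma_n^*$ is effective but small, and we do not claim that it is optimal. In particular the case $g(s)=\log(2+s^2)$ is not settled here.
\end{rem}

We now fix notation. We write $\|\cdot\|_s$ for the norm of $L^s(\R^n)$ and $f_h:=f(\cdot-h)$. Unless stated otherwise, $C$ and the constants in $\lesssim$ depend only on $n$. Frequencies are dyadic, that is, in $2^{\mathbb Z}$. The symbol of the Littlewood--Paley projection $P_{\le N}$ equals $1$ for $|\xi|\le N$ and $0$ for $|\xi|\ge2N$. We put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. Define
\[
r:=\tfrac{2n}{n-3},\qquad r':=\tfrac{2n}{n+3},\qquad \rho:=\tfrac{4n}{2n-3},\qquad \kappa:=\tfrac{2n}{6-n},
\]
with $r=\infty$ if $n=3$. Most uses of H\"older's inequality below come from
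\begin{equation}\label{Hold}
\frac1{r'}=\frac1\kappa+\frac2\rho=\frac1\kappa+\frac12+\frac1r=\frac1{2\kappa}+\frac14+\frac12 .
\end{equation}
We use the Strichartz estimates, including the endpoint \cite{KT}. The dispersive and Bernstein inequalities give
\begin{equation}\label{Disp}
\|e^{it\triangle}P_Nf\|_r\lesssim\min(N^3,|t|^{-3/2})\|P_Nf\|_{r'} .
\end{equation}
Concentration at frequency $N$ is measured by $b_N(f):=N^{-1/2}\|P_Nf\|_r$. By Bernstein's inequality,
\begin{equation}\label{Bern}
b_N(f)\lesssim\min\big(\|\nabla P_Nf\|_2,\ N^{-1}\|\nabla P_Nf\|_{2^*}\big).
\end{equation}
If $\frac1s=\frac{1-\theta}2+\frac\theta r$ with $0\le\theta\le1$, then
\begin{equation}\label{Interp}
\|P_Nf\|_s\lesssim\|\nabla f\|_2^{1-\theta}N^{\frac{3\theta}2-1}b_N(f)^\theta .
\end{equation}
The value $\theta=\frac23$ gives $s=2^*$. The value $\theta_0:=\frac{4n}{3(n+2)}$ gives $s=2p$, and
\begin{equation}\label{Theta}
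\tfrac45\le\theta_0<1,\qquad \tfrac{3\theta_0}2-1=\tfrac1p,\qquad p\theta_0\ge\tfrac{20}9 .
\end{equation}

Let us describe the proof. It is convenient to use a class of equations that is invariant under scaling. Let $F(z)=V(|z|)z$ be $C^1$ in the real sense, with $V\ge0$ nondecreasing, and suppose that
\[
V(|z|)+|F'(z)|\le\omega(|z|)|z|^q
\]
for a nondecreasing function $\omega$. Let $A\ge2$. An \emph{$A$-solution} on a compact interval $J=[t_-,t_+]$ is a solution $u\in C(J,\dot H^1)$ of $i\partial_tu+\triangle u=F(u)$, for some such $F$ and $\omega$, with $\nabla u\in L^2_tL^{2^*}_x(J)$ and
\begin{equation}\label{Asol}
\|\nabla u(t)\|_2+\big\|\omega(|u(t)|)\,|u(t)|^{\frac{q-1}2}\big\|_{2\kappa}\le A,\qquad t\in J .
\end{equation}
Note that $\kappa(q-1)=2^*$. The map $u\mapsto\lambda^{-\frac{n-2}2}u(\lambda^{-2}t,\lambda^{-1}x)$ sends $A$-solutions to $A$-solutions, with $\omega$ replaced by $\omega(\lambda^{\frac{n-2}2}\,\cdot)$. Both theorems follow from the next proposition.

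\begin{prop}\label{Key}
There is $C_*=C_*(n)$ such that every $A$-solution on $J=[t_-,t_+]$ satisfies
\begin{equation}\label{KeyA}
\|u\|_{L^{2p}_{t,x}(J)}+\|\nabla u\|_{L^2_tL^{2^*}_x(J)}\le\exp(A^{C_*}).
\end{equation}
Moreover, for $1<k\le2$ there are $m\in(2^*,\infty)$ and $C_k$, depending only on $n$ and $k$, such that $\tilde H^k\subset L^m$ and, if $\|u(t_-)\|_{\dot H^k}\le B$ with $B\ge1$,
\begin{equation}\label{KeyB}
\|u\|_{L^\infty_tL^m_x(J)}\le\exp\big(C_k(A^{C_*}+\log B)\big).
\end{equation}
\end{prop}

To prove it we fix a time $t_1$ and measure the nonlinearity at frequencies above $\lambda$ on $[t_1-\lambda^{-2},t_1]$. This quantity is small for all but polynomially many dyadic $\lambda$. Suppose it has size $\delta$ at one scale. Dispersion then splits $u$ into a free wave of size about $\delta$ and a remainder whose $L^2$ norm is about $\delta$. The interaction Morawetz inequality is cubic in the $L^2$ norm, and this gives the size $\delta^{1+c}$ at the next scale. So smallness passes to all finer scales, unless the free evolution of the data concentrates.

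Several ingredients come from earlier work. Local mass conservation, the pigeonholing of energy among scales, and the use of dispersion for the distant past are found in \cite{B,Trad}. Bounding the highest active frequency by counting scales at a single time was suggested by \cite{TNS}, and the iteration is modelled on $\epsilon$-regularity theory \cite{CKN}. The interaction Morawetz inequality is from \cite{CKSTT0}, with forced versions in \cite{CKSTT,RV,V}. For $n=3$ it is used in \cite{CKSTT,KV} to control a quintic term in $L^2_tL^1_x$. Morawetz estimates for a solution minus a free wave appear in random data theory, for instance in \cite{KMV}.

\section{A nonlinear estimate}

For an $A$-solution we write $a\lessapprox b$ if $a\le A^Cb$ with $C=C(n)$. Put
\[
H_0:=\omega(|u|)|u|^{\frac{q-1}2},\qquad H:=\omega(|u|)|u|^{q-1},\qquad W:=\omega(|u|)|u|^q .
\]
By \eqref{Asol} and Sobolev's inequality,
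\begin{equation}\label{W}
W=H|u|=H_0|u|^{p/2},\qquad \|H_0\|_{2\kappa}+\|H\|_\kappa+\|W\|_{n/2}\lessapprox1 .
\end{equation}

\begin{lem}\label{Source}
Let $u$ be an $A$-solution. Suppose that at some time $u=v+w$ with $\|\nabla v\|_2\lesssim A$. Then at that time, for every dyadic $\mu$,
\[
\|P_{>\mu}F(u)\|_{r'}\lessapprox\mu^{-1}\|v\|_{2p}^{p/2}+\|v\|_r\|w\|_2+\|w\|_\rho^2 .
\]
\end{lem}

\begin{proof}
We have $P_{>\mu}F(u)=\int\mu^n\psi(\mu h)\,(F(u)-F(u_h))\,dh$ with $\psi$ a Schwartz function, and $|F(u)-F(u_h)|\le(W+W_h)|u-u_h|$. By translation invariance it suffices to bound $\|W(u-u_h)\|_{r'}$ for all $h$. Since $W\le H(|v|+|w|)$, \eqref{Hold} gives
\[
\|W(w-w_h)\|_{r'}\lessapprox\|v\|_r\|w\|_2+\|w\|_\rho^2 .
\]
Separating the cases $|w|\ge|v|$ and $|w|<|v|$, we also have $W\lesssim H|w|+H_0|v|^{p/2}$. Hence
\[
\|W(v-v_h)\|_{r'}\lessapprox\|w\|_2\|v\|_r+\|v\|_{2p}^{p/2}\|v-v_h\|_2 .
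\]
Now use $\|v-v_h\|_2\lesssim A|h|$ and integrate in $h$.
\end{proof}

\section{A Morawetz-type estimate}

\subsection{The forced linear equation}
Define
\[
\mathcal X(w):=\|w\|_4^4\quad(n=3),\qquad
\mathcal X(w):=\iint\frac{|w(x)|^2|w(y)|^2}{|x-y|^3}\,dx\,dy\quad(n=4,5).
\]
Then
\begin{equation}\label{Rho}
\|w\|_\rho^4\lesssim\mathcal X(w)^{\frac3n}\big(\|w\|_2\|\nabla w\|_2^3\big)^{\frac{n-3}n}.
\end{equation}
This is trivial for $n=3$. For $n=4,5$, let $k_N$ be the absolute value of the kernel of $P_N$. We have $|P_Nw|^2\lesssim k_N*|w|^2$ and $k_N*k_N\lesssim N^{n-3}|x|^{-3}$. Therefore $\|P_Nw\|_4^4\lesssim N^{n-3}\mathcal X(w)$, and interpolation with $L^2$ gives
\[
\|P_Nw\|_\rho\lesssim\big(N^{n-3}\mathcal X(w)\big)^{\frac3{4n}}\min\big(\|w\|_2,N^{-1}\|\nabla w\|_2\big)^{\frac{n-3}n}.
\]
Summing over $N$ proves \eqref{Rho}.

Let $w\in C(I,H^1)$ solve $i\partial_tw+\triangle w=\mathcal N$ on a compact interval $I$, with $\mathcal N,\nabla\mathcal N\in L^2_tL_x^{2n/(n+2)}$. Put $\mathcal P:=\re(\mathcal N\nabla\bar w-w\nabla\bar{\mathcal N})$. The interaction Morawetz inequality states that, for some $c_n>0$,
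\begin{multline}\label{IM}
c_n\int_I\mathcal X(w)\,dt+\int_I\iint\frac{x-y}{|x-y|}\cdot\mathcal P(x)\,|w(y)|^2\,dx\,dy\,dt\\
\lesssim\|w\|_{L^\infty_tL^2_x}\|\nabla w\|_{L^\infty_tL^2_x}\big(\|w\|^2_{L^\infty_tL^2_x}+\|\im(\mathcal N\bar w)\|_{L^1_{t,x}}\big).
\end{multline}
We recall why. With $\mathbf j:=2\im(\bar w\nabla w)$ one has
\[
\partial_t|w|^2+\nabla\cdot\mathbf j=2\im(\mathcal N\bar w),\qquad
\partial_t\mathbf j_a=\partial_a\triangle|w|^2-4\partial_b\re(\partial_a\bar w\,\partial_bw)+2\mathcal P_a .
\]
Differentiate $\iint\frac{x-y}{|x-y|}\cdot\mathbf j(x)|w(y)|^2\,dx\,dy$ in time. The term containing $-\triangle^2|x-y|$ is a positive multiple of $\mathcal X(w)$. The two terms containing the Hessian of $|x-y|$ have a nonnegative sum, by symmetrization and the Cauchy--Schwarz inequality. The remaining terms are those in \eqref{IM}. This proves \eqref{IM} for Schwartz data and forcing. The general case follows by approximation and the endpoint Strichartz estimate.

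\subsection{A superlinear gain}
The next lemma is the only place in the proof of Proposition \ref{Key} where the defocusing sign is used.

\begin{lem}\label{Gain}
There is $C_0=C_0(n)$ with the following property. Let $u$ be an $A$-solution on $I=[\tau,\tau']$ with $|I|\le1$, and let $L\ge A^{C_0}$ be dyadic. Put
\[
v(t):=e^{i(t-\tau)\triangle}P_{\le L}u(\tau),\qquad w:=u-v .
\]
If $\|v\|_{L^2_tL^r_x(I)}\le L^{-1}$, then
\[
\|w\|_{L^\infty_tL^2_x(I)}\lessapprox L^{-1},\qquad\|w\|^2_{L^4_tL^\rho_x(I)}\lessapprox L^{-11/10}.
\]
\end{lem}

\begin{proof}
The function $w$ solves the forced equation with $\mathcal N=F(u)$ and $w(\tau)=P_{>L}u(\tau)$. By \eqref{W}, $\mathcal N$ and $\nabla\mathcal N$ lie in $L^2_tL_x^{2n/(n+2)}$. So $w\in C(I,H^1)\cap L^2_tW^{1,2^*}_x$ and \eqref{IM} applies. Also $\|\nabla v\|_2+\|\nabla w\|_2\lesssim A$ and $\|w(\tau)\|_2\lesssim A/L$.

Let $\mathfrak m:=\|w\|_{L^\infty_tL^2_x}$ and $Y:=\|w\|^2_{L^4_tL^\rho_x}$. The quantity $Y$ depends continuously on $\tau'$ and vanishes for $\tau'=\tau$. If $C_0$ is large, the conclusion implies $Y\le\frac12L^{-1}$. By a continuity argument we may therefore assume $Y\le L^{-1}$.

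\emph{Mass.} We have $\im(F(u)\bar w)=V(|u|)\im(v\bar w)$. By \eqref{Hold} and \eqref{W},
\[
\mathcal E:=\int_I\!\int W|v||w|\lessapprox\int_I\big(\|v\|_r\|w\|_\rho^2+\|v\|_r^2\|w\|_2\big)dt\le L^{-2}(1+\mathfrak m).
\]
The mass identity gives $\mathfrak m^2\le\|w(\tau)\|_2^2+2\mathcal E\lessapprox L^{-2}(1+\mathfrak m)$. Hence
\[
\mathfrak m\lessapprox L^{-1},\qquad\mathcal E\lessapprox L^{-2},
\]
and the right-hand side of \eqref{IM} is $\lessapprox L^{-3}$.

\emph{Momentum.} Let $G(z):=\int_0^{|z|}V(s)s\,ds$. Since $\nabla G(u)=\re(F(u)\nabla\bar u)$,
\[
\mathcal P=-\nabla\Pi-2\re(F(u)\nabla\bar v),\qquad\Pi:=\re(F(u)\bar w)-2G(u).
\]
Here $\Pi\in W^{1,1}$ for almost every $t$. As $V$ is nondecreasing, $2G(u)\le V(|u|)|u|^2$, so
\[
\Pi\ge-W|u||v|\ge-W|v||w|-H|u||v|^2 .
\]
We integrate by parts, using $\nabla\cdot\frac x{|x|}=\frac{n-1}{|x|}$. The term containing $\mathcal P$ in \eqref{IM} is then at least $-C(T_1+T_2+T_3)$, where
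\begin{align*}
T_1&:=\int_I\iint\frac{(W|v||w|)(x)\,|w(y)|^2}{|x-y|}\,dx\,dy\,dt,\\
T_2&:=\mathfrak m^2\int_I\sup_y\int\frac{(H|u||v|^2)(x)}{|x-y|}\,dx\,dt,\qquad
T_3:=\mathfrak m^2\int_I\!\int|F(u)||\nabla v|\,dx\,dt .
\end{align*}
Hardy's inequality for $w$ gives $T_1\lesssim A\mathfrak m\mathcal E\lessapprox L^{-3}$. Hardy's inequality for $u$ and \eqref{Hold} give $T_2\lessapprox\mathfrak m^2\|v\|^2_{L^2_tL^r_x}\lessapprox L^{-4}$. Finally $|F(u)|\le2H(|v|^2+|w|^2)$ and $\|\nabla v\|_r\lesssim L\|v\|_r$, so
\[
T_3\lessapprox\mathfrak m^2\int_I\big(\|v\|_r^2\|\nabla v\|_2+L\|v\|_r\|w\|_\rho^2\big)dt\lessapprox L^{-3}.
\]

Thus $\int_I\mathcal X(w)\,dt\lessapprox L^{-3}$. By \eqref{Rho} and H\"older's inequality in time,
\[
Y\lessapprox L^{-\frac9{2n}}L^{-\frac{n-3}{2n}}=L^{-\frac{n+6}{2n}}\le L^{-11/10}.\qedhere
\]
\end{proof}

\section{Proofs of Theorem \ref{Main} and Theorem \ref{Crit}}

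In this section we assume Proposition \ref{Key}.

For Theorem \ref{Crit}, the local solution of \cite{CW} is an $A$-solution on each compact interval of existence, with $\omega$ constant and $A=(2+E(u_0))^C$. The theorem follows from \eqref{KeyA}, because a solution with finite $L^{2p}_{t,x}$ norm can be continued.

We turn to Theorem \ref{Main}, with $\gamma_n^*:=1/C_*$. By time reversal it is enough to consider an interval of existence $J=[0,T]$. In the rest of this section constants may depend on $n,k,g$ and $\|u_0\|_{\tilde H^k}$, but not on $T$. There are three steps.

\begin{itemize}
\item \emph{A bound above the energy.} Let $m$ be given by Proposition \ref{Key} for the exponent $\min(k,2)$. Then $\mathcal K:=e+\|u\|_{L^\infty_tL^m_x(J)}$ is finite. Conservation of energy gives $\|\nabla u\|_2+\|u\|_{2^*}\lesssim1$. By \eqref{Hyp} we may take $\omega(s)=C\log^\gamma(2+s)$. Splitting at $|u|=U:=\mathcal K^{2m/(m-2^*)}$, we get
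\[
\int\omega(|u|)^{2\kappa}|u|^{2^*}dx\lesssim\omega(U)^{2\kappa}+U^{-\frac{m-2^*}2}\mathcal K^m\lesssim(\log\mathcal K)^{2\kappa\gamma}.
\]
(This plays the role of the Jensen-type inequalities of \cite{R2}.) So $u$ is an $A$-solution with $A\lesssim(\log\mathcal K)^\gamma$, and \eqref{KeyB} yields
\[
\log\mathcal K\lesssim(\log\mathcal K)^{\gamma C_*}.
\]
Since $\gamma C_*<1$, we conclude that $\mathcal K\lesssim1$ and $A\lesssim1$.

\item \emph{Spacetime bounds.} By \eqref{KeyA}, $\|u\|_{L^{2p}_{t,x}(J)}+\|\nabla u\|_{L^2_tL^{2^*}_x(J)}\lesssim1$. Summing \eqref{Bern} over $N$ gives $\|u\|_r^2\lesssim\|\nabla u\|_2\|\nabla u\|_{2^*}$, so $\|u\|_{L^4_tL^r_x(J)}\lesssim1$. For $s\ge2p$, H\"older's inequality gives
\[
\|u\|_s^s\le\|u\|_r^4\|u\|_{m(s)}^{s-4},\qquad m(s):=\tfrac{n(s-4)}{6-n},
\]
and $m(2p)=2^*$. Fix $\epsilon>0$ so small that $s:=(q+\epsilon)\frac{n+2}2$ satisfies $m(s)\le m$. Then
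\begin{equation}\label{S}
S_\epsilon(J,u):=\|u\|^q_{L^{2p}_{t,x}(J)}+\|u\|^{q+\epsilon}_{L^s_{t,x}(J)}\lesssim1 .
\end{equation}

\item \emph{Regularity and scattering.} Suppose first that $k\le3$. Split $J$ into $O(1)$ intervals on which $S_\epsilon$ is small. The Strichartz estimates and the estimate \eqref{Tame} of the appendix give $X_k(J,u)\lesssim1$. If $k>3$, so that $n\le4$, the case $k=3$ bounds $\|u\|_{L^\infty_{t,x}(J)}$, and the same argument applies. By Proposition \ref{Local} the solution is global, and the bounds hold with $T=\infty$. By \eqref{Tame}, $D^jF(u)\in L^{2(n+2)/(n+4)}_{t,x}([0,\infty))$ for $j\in\{1,k\}$. The dual Strichartz estimate now shows that $e^{-it\triangle}u(t)$ converges in $\tilde H^k$ as $t\to\infty$.\qed
\end{itemize}

\section{Proof of Proposition \ref{Key}}

Let $\ell(t):=e^{i(t-t_-)\triangle}u(t_-)$ for $t\in\R$. Fix $t_1\in J$. For dyadic $\lambda$ put $J_\lambda:=[t_1-\lambda^{-2},t_1]\cap J$ and
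\[
\phi(\lambda):=\lambda^{5/2}\int_{J_\lambda}\|P_{>\lambda}F(u(t))\|_{r'}\,dt,\qquad
\Phi(\lambda):=\sup_{\mu\le\lambda}\Big(\frac\mu\lambda\Big)^{1/5}\phi(\mu).
\]
Scaling acts on $\phi$, $\Phi$ and $b_N$ only by shifting the frequency. So when we study one scale we may assume $\lambda=1$ and $t_1=0$.

\step{1} We show that $\Phi$ is small at most scales.

\begin{lem}\label{Count}
For $0<\delta\le1$, at most $(A/\delta)^C$ dyadic numbers $\lambda$ satisfy $\Phi(\lambda)>\delta$.
\end{lem}

\begin{proof}
Apply Lemma \ref{Source} with $v=P_{\le K}u$ and $K$ dyadic. We have $\|v\|_r\lessapprox K^{1/2}$ and $\|w\|_2\lessapprox K^{-1}$. By H\"older's inequality,
\[
\|w\|_\rho\le\|w\|_2^{1/4}\|w\|_{2^*}^{3/4},\qquad\|v\|_{2p}^p\le\|v\|_r^2\|v\|_{2^*}^{p-2}.
\]
Therefore
\begin{equation}\label{Crude}
\|P_{>\mu}F(u)\|_{r'}\lessapprox\mu^{-1}\|P_{\le K}u\|_r+K^{-1/2}.
\end{equation}
The choice $K=\mu$ shows that $\phi(\mu)\lessapprox1$ for all $\mu$.

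Now let $K\geq 2$, and define
\[
e(\lambda):=\sum_N\min\Big(\frac N\lambda,\frac\lambda N\Big)^{1/2}\|\nabla P_Nu(t_1)\|_2 .
\]
By Young's inequality $\sum_\lambda e(\lambda)^2\lesssim A^2$. So $e(\lambda)\le K^{-20}$ with at most $CA^2K^{40}$ exceptions. We claim that $e(\lambda)\le K^{-20}$ implies $\Phi(\lambda)\lessapprox K^{-1/5}$. The lemma then follows by taking $K$ comparable to $(A^C/\delta)^5$.

Normalize $\lambda=1$, $t_1=0$, and let $R:=K^8$. Bernstein's inequality gives, for every $x$,
\begin{align*}
\|u(0)\|_{L^2(B(x,2R))}&\lesssim\sum_N\min\big(R^{\frac n2}N^{\frac{n-2}2},N^{-1}\big)\|\nabla P_Nu(0)\|_2\\
&\le R\,e(1/R)\le R^{3/2}e(1)\le K^{-8}.
\end{align*}
Since $\im(F(u)\bar u)=0$, a real cutoff $\chi$ satisfies $\big|\partial_t\|\chi u\|_2\big|\lesssim\|\nabla\chi\|_\infty\|\nabla u\|_2$. Hence for $t\in J_{1/K}$,
\[
\sup_x\|u(t)\|_{L^2(B(x,1))}\lesssim K^{-8}+AK^2/R\lessapprox K^{-6}.
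\]
The $L^2$ norms of the kernel of $P_{\le K}$ over the unit cubes have sum $O(K^{n/2})$. So $\|P_{\le K}u(t)\|_\infty\lessapprox K^{-7/2}$. Interpolating with $L^{2^*}$,
\[
\|P_{\le K}u(t)\|_r\lessapprox K^{-\frac7{2(n-2)}}\le K^{-1}.
\]
By \eqref{Crude}, $\phi(\mu)\lessapprox K^{-1/2}$ for $K^{-1}\le\mu\le1$. For $\mu<K^{-1}$ we have $\mu^{1/5}\phi(\mu)\lessapprox K^{-1/5}$. This proves the claim.
\end{proof}

\step{2} We pass from one scale to the next.

\begin{lem}\label{Iter}
There is $C_1=C_1(n)$ with the following property. Suppose that $0<\delta\le\delta_0:=A^{-C_1}$, that $\Phi(\lambda)\le\delta$, and that
\begin{equation}\label{Lin}
b_N(\ell(t))\le\delta^2\quad\text{for }t\in J_\lambda\text{ and }\delta^{10}\lambda\le N\le\delta^{-1}\lambda .
\end{equation}
Then $\Phi(2\lambda)\le2^{-1/5}\delta$ and $b_\lambda(u(t_1))\le\delta^{1/2}$.
\end{lem}

\begin{proof}
Normalize $\lambda=1$ and $t_1=0$. Let $L$ be the dyadic number with $\delta^{-19/20}\le L<2\delta^{-19/20}$. For $C_1$ large, $A^{C_0}\le L\le\delta^{-1}$.

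\emph{Choice of the starting time.} The function $f(s):=\mathbf 1_{J_1}(s)\|P_{>1}F(u(s))\|_{r'}$ has integral at most $\delta$. By the weak type $(1,1)$ maximal inequality there is $\tau_0\in[-\frac34,-\frac12]$ with
\begin{equation}\label{Max}
\int_{\tau_0-h}^{\tau_0}f(s)\,ds\lesssim\delta h\quad\text{for all }h>0 .
\end{equation}
Let $\tau:=\max(\tau_0,t_-)$ and $I:=[\tau,0]$, so that $J_2\subset I\subset J_1$. Define $v$ and $w$ as in Lemma \ref{Gain}. Then $v=\sum_{N\le L}v_N$, where
\begin{equation}\label{Duh}
v_N(t):=e^{i(t-\tau)\triangle}P_Nu(\tau)=P_N\ell(t)-i\int_{t_-}^\tau e^{i(t-s)\triangle}P_NF(u(s))\,ds .
\end{equation}

\emph{The free wave is small.} Put $\zeta(t):=\min(L,(t-\tau_0)^{-1/2})$, which is at least $1$ on $I$. We claim that for $t\in I$
\begin{equation}\label{vN}
\|v_N(t)\|_r\lesssim
\begin{cases}\delta N^{3/10},&N\le4,\\ \delta\,\zeta(t),&4<N\le L.\end{cases}
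\end{equation}
The linear term in \eqref{Duh} is $O(\delta\min(N^{3/10},1))$ in $L^r$. For $\delta^{10}\le N\le L$ this follows from \eqref{Lin}. For $N<\delta^{10}$ it follows from $\|P_N\ell\|_r\lesssim AN^{1/2}\le A\delta^2N^{3/10}$.

The integral in \eqref{Duh} vanishes unless $\tau=\tau_0$, so assume this. Let $\mu_0:=\min(N/4,1)$. For $\mu\le\mu_0$ we have $P_N=P_NP_{>\mu}$ and $\phi(\mu)\le\delta\mu^{-1/5}$. If $\mu<\mu_0$ and $s\in J_\mu\setminus J_{2\mu}$, then $|s|\ge(2\mu)^{-2}\ge1$, so $|t-s|\gtrsim\mu^{-2}$. By \eqref{Disp}, the times outside $J_{\mu_0}$ contribute at most
\[
C\sum_{\mu<\mu_0}\mu^3\mu^{-5/2}\phi(\mu)\lesssim\delta\mu_0^{3/10}.
\]
If $N\le4$, the times in $J_{\mu_0}$ contribute at most $CN^3\mu_0^{-5/2}\phi(\mu_0)\lesssim\delta N^{3/10}$. If $4<N\le L$, they contribute at most a constant times
\[
\int_{-\infty}^{\tau_0}\min\big(L^3,(t-s)^{-\frac32}\big)f(s)\,ds\lesssim\delta\int_{-\infty}^{\tau_0}\min\big(L^3,(t-s)^{-\frac32}\big)ds\lesssim\delta\,\zeta(t).
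\]
Here we used \eqref{Max} and the fact that the kernel is a nonincreasing function of $\tau_0-s$. This proves \eqref{vN}.

Summing \eqref{vN} gives $\|v\|_{L^2_tL^r_x(I)}\lesssim\delta(\log L)^{3/2}$. This norm is therefore at most $L^{-1}$ for $C_1$ large, and Lemma \ref{Gain} yields
\begin{equation}\label{wsmall}
\|w\|_{L^\infty_tL^2_x(I)}\lessapprox\delta^{19/20},\qquad\|w\|^2_{L^4_tL^\rho_x(I)}\lessapprox\delta^{209/200}.
\end{equation}

\emph{The next scale.} Let $t\in J_2$. Then $\zeta(t)\le2$, so $\|v(t)\|_r\lesssim\delta\log L$. By \eqref{Interp} and \eqref{vN},
\[
\|v(t)\|_{2p}\lessapprox\sum_NN^{\theta_0-1}\big(\delta\min(N^{3/10},1)\big)^{\theta_0}\lesssim\delta^{\theta_0}.
\]
The series converges because $\frac{10}{13}<\theta_0<1$. By \eqref{Theta}, $\|v(t)\|_{2p}^{p/2}\lessapprox\delta^{10/9}$. Lemma \ref{Source} and \eqref{wsmall} now give
\[
\phi(2)\lessapprox\delta^{10/9}+\delta^{39/20}\log L+\delta^{209/200}.
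\]
For $C_1$ large we get $\phi(2)\le\delta/2$, and so $\Phi(2)=\max(2^{-1/5}\Phi(1),\phi(2))\le2^{-1/5}\delta$. Finally
\[
b_1(u(0))\lesssim\|v(0)\|_r+\|w(0)\|_2\lessapprox\delta^{19/20},
\]
so $b_1(u(0))\le\delta^{1/2}$ for $C_1$ large.
\end{proof}

\step{3} We prove \eqref{KeyB}. Let $\alpha:=(k-1)/20$. By \eqref{Bern},
\[
b_N(\ell(t))\le CBN^{-20\alpha}\quad\text{for all }t\text{ and }N.
\]
With the same $C$, put $\lambda_*:=(CB\delta_0^{-12})^{1/(20\alpha)}$. By Lemma \ref{Count} there is a dyadic $\lambda_0\ge\lambda_*$ with $\log(\lambda_0/\lambda_*)\lessapprox1$ and $\Phi(\lambda_0)\le\delta_0$.

For $\lambda\ge\lambda_0$ set $\delta(\lambda):=\delta_0(\lambda_0/\lambda)^\alpha$. If $N\ge\delta(\lambda)^{10}\lambda$, then, since $20\alpha\le1$,
\[
b_N(\ell(t))\le CB\lambda^{-20\alpha}\delta(\lambda)^{-10}\le\delta_0^{12}(\lambda_0/\lambda)^{20\alpha}\delta(\lambda)^{-10}\le\delta(\lambda)^2 .
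\]
So \eqref{Lin} holds with $\delta=\delta(\lambda)$. As $2^{-1/5}\delta(\lambda)\le\delta(2\lambda)$, Lemma \ref{Iter} and induction give
\[
\Phi(\lambda)\le\delta(\lambda),\qquad b_\lambda(u(t_1))\le(\lambda_0/\lambda)^{\alpha/2}\qquad\text{for all }\lambda\ge\lambda_0 .
\]

Let $m>2^*$ be the exponent in \eqref{Interp} that corresponds to $\theta=\frac23+\frac\alpha6$. Then $\frac{3\theta}2-1=\frac\alpha4<\frac{\theta\alpha}2$. Using $b_N\lesssim A$ for $N<\lambda_0$, we obtain
\[
\|u(t_1)\|_m\lesssim A\sum_NN^{\alpha/4}\min(1,\lambda_0/N)^{\theta\alpha/2}\le C_kA\lambda_0^{\alpha/4}.
\]
Since $t_1\in J$ is arbitrary and $\log\lambda_0\le C_k(A^C+\log B)$ with $C=C(n)$, this proves \eqref{KeyB}. The same summation, with $b_N(f)\lesssim\min(1,N^{1-k})\|f\|_{\tilde H^k}$, shows that $\tilde H^k\subset L^m$.

\step{4} We bound the set of times at which $u$ concentrates. Fix $\delta:=A^{-C_2}$, where $C_2\ge C_1$ will be chosen in Step 5. Define
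\[
\Omega_M:=\{t\in J:\ b_M(u(t))>\delta^{1/2}\},\qquad\Theta(t):=\sum_MM^2\,\mathbf 1_{\Omega_M}(t).
\]
We claim that
\begin{equation}\label{Occ}
\int_J\Theta(t)\,dt\le\exp(\delta^{-C}).
\end{equation}
Let $\Lambda:=\exp(\delta^{-C})$ with $C$ large, and let $t_1\in\Omega_M$. By Lemma \ref{Count} there is a dyadic $\lambda_0\in[M/\Lambda,M]$ with $\Phi(\lambda_0)\le\delta$. If \eqref{Lin} held for every dyadic $\lambda\in[\lambda_0,M]$, then repeated use of Lemma \ref{Iter} would give $t_1\notin\Omega_M$. Hence there are $N$ and $t$ with
\[
\Lambda^{-2}\le N/M\le\Lambda,\qquad|t-t_1|\le\Lambda^2M^{-2},\qquad b_N(\ell(t))>\delta^2 .
\]
The function $t\mapsto b_N(\ell(t))$ has Lipschitz constant $O(AN^2)$. It therefore exceeds $\delta^2/2$ within distance $\delta^3N^{-2}$ of this time. Consequently
\[
\delta^7\,\mathbf 1_{\Omega_M}(t_1)\lesssim\sum_{\Lambda^{-2}\le N/M\le\Lambda}\ \int_{|t-t_1|\le\Lambda^5M^{-2}}N^2b_N(\ell(t))^2\,dt .
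\]
Multiply by $M^2$, integrate in $t_1$ and sum over $M$. By \eqref{Bern} and the endpoint Strichartz estimate,
\[
\int_J\Theta\,dt\lesssim\delta^{-7}\Lambda^5\log\Lambda\sum_N\|\nabla P_N\ell\|^2_{L^2_tL^{2^*}_x(\R)}\lesssim\delta^{-7}\Lambda^6A^2 .
\]
This is \eqref{Occ}, with a larger $C$.

\step{5} We prove \eqref{KeyA}. Let $z(t):=\|\nabla u(t)\|_{2^*}$. By \eqref{Bern}, \eqref{Interp} and \eqref{Theta},
\[
\|u(t)\|_{2p}\lessapprox\sum_{M:\,t\in\Omega_M}M^{1/p}+\sum_MM^{1/p}\min\big(\delta^{1/2},z(t)/M\big)^{\theta_0}.
\]
The first sum is comparable to its largest term, so it is $O(\Theta(t)^{1/(2p)})$. The second is $O\big(z(t)^{1/p}\delta^{(p\theta_0-1)/(2p)}\big)$. Since $p\theta_0>2$,
\begin{equation}\label{Refined}
\|u(t)\|_{2p}^{2p}\lessapprox\Theta(t)+\delta z(t)^2,
\end{equation}
and the implicit power of $A$ does not depend on $C_2$.

By \eqref{Occ} we can split $J$ into at most $\exp(\delta^{-C})$ intervals $I$ with $\int_I\Theta\,dt\le\delta$. On such an interval put $Z:=\|z\|_{L^2(I)}$. We have $|\nabla F(u)|\lesssim H_0|u|^{p/2}|\nabla u|$ and $\frac1{2\kappa}+\frac14+\frac1{2^*}=\frac{n+1}{2n}$. The Strichartz estimates and \eqref{Refined} give
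\begin{align*}
Z&\le C'A+C'\|\nabla F(u)\|_{L^{4/3}_tL^{2n/(n+1)}_x(I)}\le C'A+CA\|u\|_{L^{2p}_{t,x}(I)}^{p/2}Z\\
&\le C'A+A^C\delta^{1/4}(1+Z^2)^{1/4}Z,
\end{align*}
where $C$ and $C'$ do not depend on $C_2$. The same inequality holds on every subinterval of $I$. For $C_2=C_2(n)$ large, a continuity argument yields $Z\le2C'A$. Then $\|u\|_{L^{2p}_{t,x}(I)}\le1$ by \eqref{Refined}. Summing over the intervals proves \eqref{KeyA}, and completes the proof of Proposition \ref{Key}.\qed

\section{APPENDIX}

We prove Proposition \ref{Local}. Here $F(z)=|z|^qz\,g(|z|)$, and constants may depend on $g$, $k$ and $\epsilon$.

\subsection{Derivatives of the nonlinearity}
We use the following standard chain rule (see \cite[Appendix]{K}). Let $l\geq1$ be an integer and $\beta\ge l-1$. Let $\Psi\in C^l$ satisfy $|\Psi^{(i)}(z)|\lesssim|z|^{\beta+1-i}$ for $0\le i\le l$. Then for $0\le j\le l$,
\[
\|D^j\Psi(f)\|_{r_0}\lesssim\|f\|_{r_1}^\beta\|D^jf\|_{r_2},\qquad\tfrac1{r_0}=\tfrac\beta{r_1}+\tfrac1{r_2},\quad1<r_0,r_1,r_2<\infty .
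\]
It follows by induction on $l$ from the product and chain rules of \cite{ChW} and the Gagliardo--Nirenberg inequality.

Take $l=3$ if $n\le4$ and $l=2$ if $n=5$. Split $F$ with a smooth cutoff at $|z|\approx1$. By \eqref{Hyp}, the two pieces satisfy the hypothesis with $\beta=q$ and $\beta=q+\epsilon$. With $S_\epsilon$ defined as in \eqref{S}, we obtain for $1\le j\le l$
\begin{equation}\label{Tame}
\|D^jF(u)\|_{L^{2(n+2)/(n+4)}_{t,x}(J)}\lesssim S_\epsilon(J,u)\,\|D^ju\|_{L^{2(n+2)/n}_{t,x}(J)} .
\end{equation}
If $n\le4$ and $j>3$, then \eqref{Tame} holds with a constant that also depends on $\|u\|_{L^\infty_{t,x}(J)}$. Indeed, $F(u)$ is then the product of $q$ factors $u$ or $\bar u$ and of the factor $g(|u|)u$. One applies the product rule and the Moser estimate $\|D^j(g(|u|)u)\|_{r_2}\le C(\|u\|_\infty)\|D^ju\|_{r_2}$ (see \cite{Tay}).

\subsection{The fixed point}
Let $J=[-T,T]$ with $T\le1$. Consider the set of $u$ with $X_k(J,u)\le CM$ and $u-e^{it\triangle}u_0\in L^{2(n+2)/n}_{t,x}(J)$. It is complete for the distance $\|u-\tilde u\|_{L^{2(n+2)/n}_{t,x}(J)}$.

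Since $k>1$, Sobolev's inequality and H\"older's inequality in time give $S_\epsilon(J,u)\le C(M)T^c$ on this set, for small $\epsilon$ and some $c>0$. Also $F(u)\in L^\infty_tL_x^{2n/(n+2)}$, and $\|u\|_{L^\infty_{t,x}}\lesssim M$ if $k>3$. By H\"older's inequality,
\[
\|F(u)-F(\tilde u)\|_{L^{2(n+2)/(n+4)}_{t,x}}\lesssim\big(S_\epsilon(J,u)+S_\epsilon(J,\tilde u)\big)\|u-\tilde u\|_{L^{2(n+2)/n}_{t,x}} .
\]
Together with \eqref{Tame} and the Strichartz estimates, this shows that the Duhamel map is a contraction of the set for $T=T(M)$ small. The same estimates give uniqueness and continuity in $\tilde H^k$.

Finally, let $u_N:=P_{\le N}u$. Then
\[
\tfrac d{dt}E(u_N)=\re\big\langle i\triangle u_N-iP_{\le N}F(u),\,F(u_N)-P_{\le N}F(u)\big\rangle .
\]
As $N\to\infty$, the second entry tends to zero in $L^2_{t,x}$, and its gradient tends to zero in $L^{2(n+2)/(n+4)}_{t,x}$. Since $F(u)\in L^2_{t,x}$ and $\nabla u\in L^{2(n+2)/n}_{t,x}$, the energy is conserved.\qed

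\end{document}
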